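\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{block}[theorem]{}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\s}{\mathfrak s}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{\large\bf ISOTOPIC RIBBON SURFACES WHICH ARE NOT 1-ISOTOPIC}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In the work of Bobtcheva and Piergallini, 4-dimensional 2-handlebodies are described through ribbon surfaces in $B^4$ taken up to 1-isotopy, and it is left open whether 1-isotopy is the same as isotopy. We show that it is strictly finer: there are isotopic orientable ribbon surfaces such that every isotopy between them creates a local maximum. The obstruction comes from the one-parameter Seiberg--Witten equations on a closed 4-manifold containing the double of the exterior of a ribbon annulus.
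\end{abstract}

\section{Introduction}

A surface properly embedded in $B^4$ is called \emph{ribbon} if the radial function restricts to a Morse function on it without local maxima in the interior. Such a surface is made of disks and bands. It is natural to compare two of them by isotoping and sliding the bands and by creating or cancelling disk--band pairs. The resulting relation, called \emph{1-isotopy}, was introduced by Bobtcheva and Piergallini \cite{BP04}, who generated it by four local moves of diagrams. It underlies their description of 4-dimensional 2-handlebodies as branched coverings of $B^4$, and hence their construction of a universal Hopf algebra invariant \cite{BP06,BP12}.

A general isotopy between two ribbon surfaces may also create local maxima and cancel them later. Whether this can always be avoided is left open in \cite{BP04} and again in the Introduction of \cite{BP06}. The question can be seen as a one-parameter version of the slice--ribbon problem. It is the embedded analog of the question whether diffeomorphic 2-handlebodies are related without using 3-handles (cf.\ Gompf \cite{Go}), and of the generalized Andrews--Curtis conjecture. The relative form of the latter was recently disproved by Sadofschi Costa \cite{SC}. His method is different from ours and concerns 2-complexes only.

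\medskip

In the present work we answer the question in the negative. All isotopies are smooth and ambient, and they are allowed to move the boundary. We call an isotopy $F_\tau$ a \emph{ribbon isotopy} if, for every $\tau$, the Hessian of $|x|^2$ restricted to $F_\tau$ has a positive eigenvalue at each critical point. Since 1-isotopy involves only disks and bands, 1-isotopic surfaces are ribbon isotopic (cf.\ \cite[Section 1]{BP04}).

\begin{theorem}\label{main}
There are two orientable ribbon surfaces in $B^4$ which are isotopic but not ribbon isotopic, even as unoriented surfaces. In particular, they are not 1-isotopic. Moreover, for every $n$ there is an isotopy class containing at least $2^n$ distinct 1-isotopy classes.
\end{theorem}

For oriented surfaces the example takes a simple form. We write $-G$ for the surface $G$ with the opposite orientation.

\begin{theorem}\label{reverse}
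There is an oriented ribbon surface $G$, consisting of an annulus and a planar surface, which is isotopic to $-G$, while no isotopy from $G$ to $-G$ restricts to a ribbon isotopy of the annulus. The same holds for every ribbon surface isotopic to $G$.
\end{theorem}

The planar component is a punctured disk, and it serves only to record what an isotopy does to the complement of the annulus. The essential point is the following statement, in which $F\cup D$ need not be ribbon.

\begin{theorem}\label{disk}
There are a ribbon annulus $F\subset B^4$ and an oriented properly embedded disk $D\subset B^4-F$ with the following properties.
\begin{itemize}
\item[a)] Some orientation preserving diffeomorphism of $B^4$ preserves $F$, $D$ and each component of $\partial F$, and reverses the orientations of $F$ and $D$.
\item[b)] Let $u_\tau$ be an ambient isotopy such that $u_\tau(F)$ is a ribbon isotopy and $u_1$ preserves $F$ and each component of $\partial F$. Then $u_1(D)$ is not isotopic to $-D$ in $B^4-F$.
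\end{itemize}
Property b) holds for every pair diffeomorphic to $(F,D)$ in which the annulus is ribbon.
\end{theorem}

Let us outline the argument. The double of $F$ is a torus in $S^4$. We glue its exterior to the complement of a fiber in the $K3$ surface, obtaining a closed manifold $Z$. For a spin$^c$ structure of expected dimension $-1$, the parameters for which the Seiberg--Witten equations have no solution fall into two classes, according to the parity of the number of solutions met along a path. An essential oriented sphere $S$ of square zero selects one class, $t(S)$.

The double of $D$ is such a sphere. Surgery on it gives a knot surgered $K3$ surface, and this forces $t(S)\ne t(-S)$. On the other hand, the absence of maxima on $F$ also selects a class, which does not change under ribbon isotopy. Hence a ribbon isotopy cannot reverse $D$. What makes the example work is that $F$ can be made ribbon, although its symmetric description has a maximum (Proposition \ref{ribbon}).

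\medskip

The tools are known ones. The one-parameter invariants are due to Ruberman \cite{Ru98,Ru01}. We use the gluing formula of Baraglia and Konno \cite{BK} and the knot surgery formula of Fintushel and Stern \cite{FS}, which are combined to detect diffeomorphisms, for instance, in \cite{AR}. Stretching a neck around a surface goes back to Kronheimer and Mrowka \cite{KM}. Konno \cite{Ko} and Baraglia \cite{Ba20} used it in families, and Konno's idea of comparing disjoint surfaces is the model for Proposition \ref{barrier}. Yasui \cite{Ya} drew gauge theoretic consequences from the spheres that 2-handles produce in $X\#\overline X$. Our annulus is a twist-spun and turned surface, of the kind studied in \cite{Bo,Ki,JMZ}. The new points are the invariant of ribbon isotopy and the example to which it applies.

\bigskip
\centerline{\bf Comments and open questions}

\begin{itemize}
\item[a)] The surfaces of Theorem \ref{main} can be taken with the same boundary and isotopic relative to it. Indeed, the motion of the boundary can be absorbed in a collar without creating critical points.
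\item[b)] In the language of \cite{BP06}, the functor from the category $\mathcal S$ of ribbon surface tangles to surface tangles modulo isotopy is not faithful. So no additional move that can be performed without maxima will turn 1-isotopy into isotopy.
\item[c)] Our surfaces are disconnected, and the proof uses this. We do not know if there are connected examples, in particular if two isotopic ribbon disks must be 1-isotopic. We make no claim about the Andrews--Curtis conjecture, or about diffeomorphic 2-handlebodies.
\end{itemize}

\medskip
\centerline{\bf Contents}
\smallskip
\noindent
1. Introduction\\
2. Barriers for the Seiberg--Witten equations\\
3. The annulus $F$ and the disk $D$\\
4. From ribbon annuli to barriers. Proof of Theorem \ref{disk}\\
5. From the disk to ribbon surfaces. Proofs of Theorems \ref{reverse} and \ref{main}\\
6. Appendix: capping off an unlink

\section{Barriers for the Seiberg--Witten equations}

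\begin{block}\label{torsor}
In this section $Z$ is a closed connected oriented 4-manifold with $b^+(Z)\ge3$, and $\s$ is a spin$^c$ structure whose Seiberg--Witten moduli space has expected dimension $-1$. We put $c=c_1(\s)$. A \emph{parameter} is a pair $(g,\eta)$ of a metric and a self-dual 2-form. We call it \emph{empty} if the equations
$$D_A\Phi=0,\qquad F_A^+=q(\Phi)+i\eta$$
have no solution, reducible or not.

We recall the basic facts from \cite{Ru98,Ru01}. The empty parameters form an open dense set. Along a generic path between two of them there are finitely many solutions up to gauge. Since $b^+\ge3$, the parity of their number does not depend on the path.

We identify two empty parameters when this number is even, and denote the quotient set by $\T(Z,\s)$. It has at most two elements. Parameters joined by a path of empty parameters have the same class. An orientation preserving diffeomorphism which preserves $\s$ acts on $\T(Z,\s)$, and by definition its mod 2 Seiberg--Witten invariant is 1 exactly when this action has no fixed point.
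\end{block}

With this terminology, a special case of the gluing formula in \cite{BK} reads as follows (it is restated in this form in \cite{Ba23}). Here $\s_0$ is the spin$^c$ structure on $S^2\times S^2$ with $c_1=0$.

\begin{theorem}[Baraglia--Konno]\label{BK}
Let $X$ be a closed simply connected 4-manifold with $b^+(X)\ge2$, and let $\s'$ be a spin$^c$ structure of expected dimension $0$ with odd Seiberg--Witten invariant. Let $\rho$ be an orientation preserving diffeomorphism of $S^2\times S^2$ which is the identity on a ball and acts as $-1$ on $H_2$. Then $\mathrm{id}\#\rho$ acts without fixed points on $\T(X\#(S^2\times S^2),\s'\#\s_0)$.
\end{theorem}

\begin{block}\label{defbarrier}
A \emph{barrier} is an oriented surface $\Sigma\subset Z$ with trivial normal bundle, which is either a torus with $c\cdot\Sigma\ne0$, or a sphere with $c\cdot\Sigma=0$ and $[\Sigma]\neq0$ in $H_2(Z;\R)$.

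Choose a tubular neighborhood $\Sigma\times D^2$ and a collar $\Sigma\times S^1\times[0,1]$ of its boundary, which we call the \emph{neck}. A metric $g$ and a closed 2-form $\omega$ on $Z$ are \emph{adapted} to $\Sigma$ if on the neck $g$ is the product metric, where:
\begin{itemize}
\item[a)] if $\Sigma$ is a torus, it has a chosen flat metric and $\omega=0$ on the neck;
\item[b)] if $\Sigma$ is a sphere, it has curvature 1 and on the neck $\omega$ is $\varepsilon$ times its area form, with $0<\varepsilon<\varepsilon_0$.
\end{itemize}
The universal constant $\varepsilon_0$ is fixed in the next proof. Adapted pairs exist and form a convex set. Replacing $[0,1]$ by $[0,\ell]$, and extending $g$ and $\omega$ in the obvious way, we get a parameter $(g,\omega^+)$ with neck of length $\ell$.
\end{block}

\begin{lemma}\label{empty}
Let $(g,\omega)$ be adapted to finitely many barriers with disjoint necks. There is $\ell_0$ such that the stretched parameter is empty as soon as one of the necks has length at least $\ell_0$, whatever the other lengths are. The same $\ell_0$ works for a compact family of adapted pairs.
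\end{lemma}

\begin{proof}
Let $(A,\Phi)$ be a solution. The Weitzenb\"ock formula gives
$$\int_Z|\Phi|^4\le k\int_Z (k|\omega|-\mathrm{scal})_+\,|\Phi|^2,
\qquad\text{hence}\qquad
\int_Z|\Phi|^4\le k^2\int_Z(k|\omega|-\mathrm{scal})_+^2,$$
with $k$ a universal constant. We take $\varepsilon_0=2/k$. Then the last integrand vanishes on all the necks, so $\int|\Phi|^4$ is bounded independently of their lengths.

The real 2-form $\alpha=-iF_A-\omega$ is closed, and $\alpha^+=-iq(\Phi)$. Its cohomology class $\pm2\pi c-[\omega]$ does not depend on the lengths. Therefore
$$\int_Z|\alpha|^2=2\int_Z|\alpha^+|^2-\int_Z\alpha\wedge\alpha$$
is bounded independently of the lengths as well.

For each barrier $\Sigma$, the period $\int_\Sigma\alpha$ is not zero: it is $\pm2\pi\,c\cdot\Sigma$ for a torus and $-4\pi\varepsilon$ for a sphere. Applying the Cauchy--Schwarz inequality on the slices $\Sigma\times\{\mathrm{pt}\}$, we see that the integral of $|\alpha|^2$ over a neck of length $\ell$ is at least a positive constant times $\ell$. This bounds each of the lengths. All the constants are uniform over compact families.
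\end{proof}

By the lemma and convexity, the class of the stretched parameter for $\ell$ large does not depend on the adapted pair. We denote it by $t(\Sigma)\in\T(Z,\s)$. It is natural under diffeomorphisms preserving $\s$, and it is unchanged when $\Sigma$ and its neck are moved by an ambient isotopy. For a sphere $S$ the oriented tubular neighborhood is unique up to ambient isotopy, so $t(S)$ depends only on the oriented isotopy class of $S$. For a torus we consider the neck and the flat metric as part of the data.

\begin{proposition}\label{barrier}
If a torus barrier $\Theta$ and a sphere barrier $S$ are disjoint, then $t(S)=t(\Theta)=t(-S)$.
\end{proposition}

\begin{proof}
The classes of $S$ and $\Theta$ are linearly independent, because $[S]\neq0$, $c\cdot S=0$ and $c\cdot\Theta\ne0$. So there is a real cohomology class vanishing on $\Theta$ and positive on $S$. A small multiple of it has a representative which, with a suitable metric, is adapted to both barriers. Start with the neck of $\Theta$ long, lengthen the neck of $S$, and then shorten the neck of $\Theta$. By Lemma \ref{empty} this is a path of empty parameters, hence $t(\Theta)=t(S)$. The same argument applies to $-S$.
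\end{proof}

\section{The annulus $F$ and the disk $D$}\label{example}

\begin{block}\label{defF}
Let $p_1,p_2$ be the poles of $S^2=\partial B^3$, and let $H_1,H_2$ be the corresponding hemispheres. Let $\kappa\subset B^3$ be an arc from $p_1$ to $p_2$ tied in a figure-eight knot $K$. We put
$$P=S^1\times B^3,\qquad F=S^1\times\kappa\subset P,\qquad J_i=S^1\times\{p_i\},\qquad J=\partial F=J_1\cup J_2.$$
On the torus $S^1\times(\text{equator})\subset\partial P$ consider the curves $\lambda=S^1\times\{\mathrm{pt}\}$, $\mu=\{\mathrm{pt}\}\times(\text{equator})$, and the diagonal $\gamma$, whose class is $\lambda+\mu$.

Surgery along $\gamma$, with framing $\pm1$ relative to the torus, amounts to regluing $S^1\times H_2$ to $S^1\times H_1$ by a Dehn twist along $\gamma$. We choose the sign for which the meridian of $S^1\times H_2$ is glued to $\mu-\gamma=-\lambda$, and attach a 2-handle $h$ to $P$ along $\gamma$ with this framing.

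The handle $h$ cancels the 1-handle of $P$, so $B=P\cup h$ is a 4-ball. We define $D$ to be the cocore of $h$. It is a trivial disk in $B$, disjoint from $F$. The link $J\subset\partial B$ is a Hopf link with meridians $\mu$ and $\pm\lambda$, and $\partial D$ is parallel to $\gamma$. Hence, orienting $J$ as the boundary of $F$ and $D$ suitably,
\begin{equation}\label{linking}
\lk(\partial D,J_1)=1,\qquad \lk(\partial D,J_2)=-1.
\end{equation}
The two signs are opposite because $F\cap D=\emptyset$.
\end{block}

\begin{lemma}\label{symmetry}
There is an orientation preserving diffeomorphism $f$ of $B$ which preserves $F$, $D$, $J_1$ and $J_2$, and reverses the orientations of $F$ and $D$.
\end{lemma}

\begin{proof}
The oriented figure-eight knot is isotopic to its mirror image. So the reflection of $B^3$ in a plane through the poles is isotopic, relative to the boundary, to a diffeomorphism $r$ with $r(\kappa)=\kappa$. Put $f(\theta,x)=(-\theta,r(x))$ on $P$.

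With the reflection plane suitably chosen, $f$ preserves $\gamma$. In coordinates $(z,w)\in S^1\times D^2$ around $\gamma$, given by the torus framing, it is $(z,w)\mapsto(\bar z,\bar w)$. This formula is not affected by changing the framing. So $f$ extends over $h=D^2\times D^2$ by complex conjugation, which reverses the cocore.
\end{proof}

\begin{proposition}\label{ribbon}
There is an orientation preserving diffeomorphism $B\to B^4$ taking $F$ to a ribbon surface.
\end{proposition}

\begin{proof}
We describe surfaces by their level sets, starting from the boundary and moving inward. So a local maximum is the birth of an unknot, a saddle is a band move, and a local minimum is the capping of an unknot.

\smallskip
\emph{Step 1: a bridge position for $\kappa$.} Identify $S^2$ with the quotient of $\R^2$ by the group generated by the half-turns about the points of $\Z^2$, in such a way that $p_1=(0,0)$ and $p_2=(0,1)$. Let $\sigma$ be the image of the segment from $(1,0)$ to $(1,1)$. Let $\beta$ and $\beta_0$ be the images of the segments with direction vector $(5,3)$ starting from $p_1$ and $p_2$ respectively.

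Since $K$ is the 2-bridge knot of type $5/3$, the arc $\kappa$ can be placed in a collar of $S^2$ as follows. Moving inward from $p_1$ and $p_2$, we meet one local maximum, which creates the two ends of $\sigma$. Then we meet two local minima, along $\beta$ and $\beta_0$.

The interior of $\beta$ meets $\sigma$ in two points, namely $(1,\frac35)$ and $(3,\frac95)\sim(1,\frac15)$. The triangle with vertices $(1,\frac35)$, $(3,\frac95)$, $(1,\frac15)$ has the point $(2,1)\sim p_2$ as the midpoint of one side. It projects onto a bigon between $\beta$ and $\sigma$. This bigon contains $p_2$, and it contains neither $p_1$, nor the ends of $\sigma$, nor any other part of $\beta$.

Thus $\beta$ is obtained from an arc $\beta^-$, whose interior misses $\sigma$, by pushing out a thin finger. The finger follows a path $\tau$ which crosses $\sigma$ once and ends at $p_2$, and its tip goes around $p_2$. Up to isotopy, we can assume that $\sigma$ and $\beta^-$ lie in the interior of $H_1$, and that $\tau\cap H_2$ is a radius of $H_2$.

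\smallskip
\emph{Step 2: the levels of $F$.} After a small perturbation, the circle of maxima of $S^1\times\kappa$ gives the birth of an unknot $O$ followed by a band move $b$. The disk bounded by $O$ and the band $b$ together form the annulus $\Sigma=S^1\times\sigma$. At this point the level link is $J\cup\partial\Sigma$. The two circles of minima give two band moves, along $\{\theta_0\}\times\beta$ and $\{\theta_0\}\times\beta_0$, followed by two capping disks. From now on we use the names $\beta$, $\beta_0$ and $\tau$ for the copies in $\{\theta_0\}\times S^2$.

We choose $\theta_0$ so that the thin finger misses $\gamma$, and perturb $\beta_0$ so that it misses $\gamma$ too. Since also $\Sigma$ misses $\gamma$, the birth and the three band moves take place in a collar of $\partial B=S^3$. The complement of this collar is a smaller copy $B'=P'\cup h'$ of $B$, and $F\cap B'$ consists of two disks pushed in from $\partial P'$.

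These two disks form a ribbon surface in $B'$. Indeed, we can assume that they meet the attaching solid torus of $h'$ in meridian disks. These are parallel copies of the cocore of $h'$, which we identify with a flat disk in the ball $B'$. The rest of the two disks consists of planar surfaces lying in $\partial B'$, and these can be pushed in with only saddles and minima. So the birth of $O$ is the only maximum of $F$.

\smallskip
\emph{Step 3: moving $\beta$ off $\Sigma$.} We work in the level sphere $S^3=(S^1\times H_1)\cup(S^1\times H_2)$ containing the link $J\cup\partial\Sigma$. Let $\tau_1$ be the part of $\tau$ in $H_1$, starting slightly after the base of the finger and before the crossing with $\sigma$. Let $x$ be its endpoint on the equator.

By our choice of the framing, the circle $S^1\times\{x\}$ bounds a meridian disk of $S^1\times H_2$. We can take this disk to contain the remaining part of $\tau$ and to meet $J_2$ only at the end of $\tau$. Its union with the annulus $S^1\times\tau_1$ is an embedded disk $R$ with the following properties:
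\begin{itemize}
\item[a)] $R$ contains the path $\tau$, apart from a short initial piece;
\item[b)] $R$ misses $\beta^-$ and meets the link $J\cup\partial\Sigma$ only at the end of $\tau$;
\item[c)] $\partial R$ misses $\Sigma$.
\end{itemize}

Rotate the finger about $\tau$ until it lies in $R$, collecting all the twisting at its base, outside $R$. Then $\beta\cap R$ is a single arc. It cuts $R$ into two disks, and the one not containing $\tau$ is disjoint from the link and from the rest of $\beta$. Push the arc across this disk to $\partial R$. By c), the new $\beta$ meets $\Sigma$ only at its endpoint on $\partial\Sigma$.

This isotopy takes place in the complement of the link. We extend it inward as a level preserving ambient isotopy, so it creates no critical points.

\smallskip
\emph{Step 4: the cancellation.} Choose the band $b\subset\Sigma$ away from the endpoint of $\beta$. The two band moves are now disjoint, so we can perform $\beta$ first. It joins $J_1$ to $O$ and misses the interior of the disk bounded by $O$. Hence it cancels the birth of $O$, and no maxima are left.
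\end{proof}

From now on we identify $B$ with $B^4$ by any orientation preserving diffeomorphism which makes $F$ ribbon. Nothing below depends on this choice.

\section{From ribbon annuli to barriers}

\begin{block}\label{defZ}
Let $E$ be the exterior of $F$. Then $E=(S^1\times N)\cup h$, where $N$ is the exterior of $\kappa$ in $B^3$. Its boundary is the union of $\partial_+E\subset S^3$ and of the circle bundle $L=T^2\times[0,1]$ over $F$, where $H_1(T^2)$ has the basis $\lambda,\mu$. Since $H_*(S^1\times N,L)=0$, we have
\begin{equation}\label{homology}
H_2(E,\partial_+E)\cong H^2(E,L)\cong\Z,\qquad \ker\big(H_1(L)\to H_1(E)\big)=\Z\gamma .
\end{equation}
We double $E$ along $\partial_+E$. The resulting manifold $\widehat E$ has boundary $T^2\times S^1$, where the last factor is the double of $[0,1]$.

Take an elliptic $K3$ surface with a section and with only nodal singular fibers. Let $T^2\times D^2$ be a neighborhood of a regular fiber, trivialized by means of the group structure of the fibers, and let $C$ be its closed complement. We need three standard properties of $C$ (cf.\ \cite[Chapters 3 and 8]{GS}).
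\begin{itemize}
\item[a)] The fiberwise inversion restricts to $(-1)\times\mathrm{id}$ on $\partial C=T^2\times S^1$, and it preserves the homology class of an oriented fiber $T\subset C$.
\item[b)] For every $y\in T^2$, the circle $\{y\}\times S^1$ bounds a punctured torus $\Theta_y\subset C$ over which the product framing extends, with $\Theta_y\cdot T=\pm1$. Indeed, smoothing the union of the section and a fiber gives a torus of square $-2+2=0$.
\item[c)] Some curve in $T^2\times\{\mathrm{pt}\}$ bounds a vanishing disk in $C-T$, with framing $-1$ relative to the fiber.
\end{itemize}
We identify the two tori $T^2$ in such a way that $\gamma$ corresponds to the curve in c) and the orientations fit, and put
$$Z=\widehat E\cup_{T^2\times S^1}C.$$
The double of the oriented disk $D$ is an oriented sphere $S\subset Z$ with trivial normal bundle.
\end{block}

\begin{proposition}\label{sign}
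The manifold $Z$ is simply connected and spin, with $b^+(Z)=4$. The spin$^c$ structure $\s$ with $c_1(\s)=4\,\mathrm{PD}[T]$ has expected dimension $-1$. The sphere $S$ is a barrier for it, and $t(S)\ne t(-S)$.
\end{proposition}

\begin{proof}
Consider the manifold $X=(S^1\times\widehat N)\cup C$, where $\widehat N$ is the double of $N$ along $N\cap S^2$. Here $\widehat N$ is the exterior of $K\#\overline K$, and the double of $[0,1]$ is its longitude. So $X$ is the result of knot surgery on a fiber of the $K3$ surface. By \cite{FS} it is homotopy equivalent to $K3$, and its Seiberg--Witten invariant is
$$\Delta_{K\#\overline K}(z)=(z-3+z^{-1})^2=z^2-6z+11-6z^{-1}+z^{-2},\qquad z=\exp(2[T]).$$
In particular, the spin$^c$ structure $\s'$ with $c_1(\s')=4\,\mathrm{PD}[T]$ has invariant $\pm1$.

The double of $h$ is $D^2\times S^2$. Hence $Z$ is obtained from $X$ by surgery on the circle $\gamma$, and $S$ is the belt sphere. The circle $\gamma$ is parallel to the curve of \ref{defZ}\,c), so it bounds an embedded disk in $X-T$. The framing induced by this disk and the surgery framing both differ by one twist from the torus framing. Thus they agree in $\pi_1(SO(3))=\Z/2$, and
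$$Z\cong X\#(S^2\times S^2),$$
with $T$ in the first summand and $S=S^2\times\{\mathrm{pt}\}$ in the second. It follows that $\s=\s'\#\s_0$, that $\s$ has expected dimension $-1$, and that $S$ is a barrier.

Let $\rho$ be the product of two reflections of $S^2$, chosen so that $\rho(S)=-S$, and isotoped away from $S$ to be the identity on a ball. Then $\mathrm{id}\#\rho$ takes $t(S)$ to $t(-S)$. These two classes differ by Theorem \ref{BK}.
\end{proof}

\begin{block}\label{admissible}
We now show how the absence of maxima selects an element of $\T(Z,\s)$. Let $\varphi$ be a function on $E$ and let $\xi$ be its gradient for some metric. We call the pair $(\varphi,\xi)$ \emph{admissible} if:
\begin{itemize}
\item[a)] $\xi$ points into $E$ along $L$ and out of $E$ along $\partial_+E$;
\item[b)] $\varphi$ has finitely many critical points, and its Hessian has at least two positive eigenvalues at each of them.
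\end{itemize}
We call it \emph{regular} if moreover $\varphi$ is Morse and $\xi$ is Morse--Smale. A regular pair builds $E$ from $L$ with handles of index at most 2. The ascending manifolds of its critical points of index 2 are disks with boundary in $\partial_+E$, which we call the \emph{cocores}.

The double of a cocore is a sphere in $Z$ with trivial normal bundle and disjoint from $T$. We call the cocore \emph{essential} if this sphere is a barrier. Essential cocores exist. Indeed, read from $\partial_+E$ the decomposition has no handles of index less than 2, so the cocores generate $H_2(E,\partial_+E)\cong\Z$. The doubling homomorphism from this group to $H_2(Z;\R)$ is injective, because it takes $[D]$ to $[S]\ne0$.
\end{block}

\begin{proposition}\label{invariant}
For a regular pair $(\varphi,\xi)$, the class $t(S')$ is the same for the doubles $S'$ of all the essential cocores, with either orientation. Denote it by $t(\varphi,\xi)$. Two regular pairs joined by a path of admissible pairs have the same class.
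\end{proposition}

\begin{proof}
Let $(\varphi,\xi)$ be admissible. By \ref{admissible}\,b), the points whose forward trajectory converges to a critical point lie in a countable union of invariant submanifolds of dimension at most 2. These meet $L$ in dimension at most 1. Hence, for almost every $y\in T^2$, all the trajectories starting from the arc $\{y\}\times[0,1]\subset L$ reach $\partial_+E$.

For such a $y$, these trajectories sweep out an embedded disk, bounded by $\{y\}\times[0,1]$ and by an arc in $\partial_+E$. Its double is a disk in $\widehat E$ bounded by $\{y\}\times S^1$. The product framing extends over it, as one sees by varying $y$. Adding the surface $\Theta_y$ of \ref{defZ}\,b), we obtain a torus $\Theta\subset Z$ with
$$\Theta\cdot\Theta=0,\qquad c_1(\s)\cdot\Theta=\pm4.$$
So $\Theta$ is a barrier.

If the pair is regular, then $\Theta$ is disjoint from the doubles of all the cocores, since the trajectories in a cocore do not come from $L$. By Proposition \ref{barrier}, we have $t(S')=t(\Theta)=t(-S')$ for every essential cocore. This proves the first statement, and it shows that
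\begin{equation}\label{theta}
t(\varphi,\xi)=t(\Theta)\quad\text{for every choice of $y$ as above.}
\end{equation}

Now let $(\varphi_\tau,\xi_\tau)$ be a path of admissible pairs. We can assume it generic, so that it is regular for a dense set of times. Given any time $\tau_0$, choose $y$ as above for $(\varphi_{\tau_0},\xi_{\tau_0})$. The trajectories reach $\partial_+E$ transversely, so the same $y$ works for all $\tau$ near $\tau_0$, and the corresponding tori are isotopic. By \eqref{theta}, the class $t(\varphi_\tau,\xi_\tau)$ is constant on the regular times near $\tau_0$. Compactness of $[0,1]$ concludes the proof.
\end{proof}

\begin{lemma}\label{morse}
The ribbon annulus $F$ determines a regular pair $(\varphi,\xi)$ on $E$, up to paths of admissible pairs. If $u_\tau$ is an ambient isotopy such that $u_\tau(F)$ is a ribbon isotopy and $u_1(F)=F$, then $(\varphi,\xi)$ is joined to its pullback under $u_1$ by a path of admissible pairs.
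\end{lemma}

\begin{proof}
Being a ribbon isotopy is an open condition. So we can assume that the family $F_\tau=u_\tau(F)$ is generic, misses the origin, and is radial near $S^3$. Choose smooth positive functions $d_\tau$ on $B^4-F_\tau$, which near $F_\tau$ are the distance from $F_\tau$, and near $S^3$ do not depend on the radius. For this we use a metric which is a product near $S^3$. Put
$$\varphi_\tau=|x|^2+\varepsilon\log d_\tau\qquad\text{on}\qquad E_\tau=\{d_\tau\ge\delta\},\qquad 0<\delta\ll\varepsilon\ll1 .$$
The gradient of $\varphi_\tau$ points into $E_\tau$ along $\{d_\tau=\delta\}$ and out of it along $S^3$.

There is a nondegenerate minimum near the origin. At any other critical point, the gradient of $|x|^2$ is opposite to that of $\varepsilon\log d_\tau$. So such a point lies at distance of order $\varepsilon$ from $F_\tau$, over a small neighborhood of a critical point of $|x|^2$ restricted to $F_\tau$.

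Over this neighborhood, consider the normal disk at a point $y\in F_\tau$. In suitable normal coordinates $(v,w)$, the function is to first order
$$|y|^2+a(y)\,v+\varepsilon\log\sqrt{v^2+w^2},\qquad a(y)>0.$$
It has a single critical point, near $(-\varepsilon/a(y),0)$, which is nondegenerate of index 1. Up to an additive constant, the critical value is a function of $y$ which tends to $|y|^2$ in the $C^\infty$ topology as $\varepsilon\to0$.

So the remaining critical points of $\varphi_\tau$ correspond to those of a small perturbation of the generic family $|x|^2$ on $F_\tau$. The Hessian gains one negative and one positive eigenvalue. Since the Hessian on $F_\tau$ has a positive eigenvalue, that of $\varphi_\tau$ has at least two.

Modifying $u_\tau$ near $F$, we can assume that $u_\tau(E_0)=E_\tau$, where $E_0=E$. Pulling back $\varphi_\tau$ and its gradient by $u_\tau$ gives the required path. Applied to the constant isotopy, the same construction shows that the choices do not matter.
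\end{proof}

\begin{block}
\emph{Proof of Theorem \ref{disk}.} Property a) is given by Lemma \ref{symmetry} and Proposition \ref{ribbon}.

To prove b), put $u=u_1$. We can assume that $u$ preserves $E$ and is radial near $S^3$, so that it doubles to a diffeomorphism of $\widehat E$. It preserves each end of $L=T^2\times[0,1]$, and hence the orientation of $T^2$. It preserves up to sign the meridian $\mu$, and also $\gamma$ by \eqref{homology}. Since $\mu$ and $\gamma$ form a basis, $u$ acts on $H_1(T^2)$ as $\pm1$. The double of $u$ also fixes the class of the last factor of $T^2\times S^1$.

Diffeomorphisms of the 3-torus are determined up to isotopy by their action on $H_1$ \cite{Wa}. So, by \ref{defZ}\,a), the double of $u$ extends to a diffeomorphism $\hat u$ of $Z$ which preserves $[T]$, and therefore $\s$.

Let $(\varphi,\xi)$ be the pair of Lemma \ref{morse}. By that lemma and Proposition \ref{invariant}, it has the same class as its pullback under $u$. As $\hat u$ takes doubled cocores of the latter to doubled cocores of the former, it fixes $t(\varphi,\xi)$. But $\T(Z,\s)$ has only two elements, so $\hat u$ acts trivially on it.

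If $u(D)$ were isotopic to $-D$ in $B^4-F$, then $\hat u(S)$ would be isotopic to $-S$. This would give $t(S)=t(-S)$, contradicting Proposition \ref{sign}. \qed
\end{block}

\section{From the disk to ribbon surfaces}

\begin{block}
Let $G\subset B^4$ be a properly embedded surface. Let $\alpha$ be an arc from an interior point of $G$ to $S^3-\partial G$, otherwise disjoint from $G$. Removing a regular neighborhood of $\alpha$ from $B^4$, we get a new surface in a 4-ball, defined up to isotopy. We say that it is obtained by \emph{puncturing} $G$ along $\alpha$. Its boundary has a new component, which is a split unknot. We recover $G$ by capping off this unknot in an outer collar. We write $G_A$ for the result of puncturing along a system $A$ of disjoint arcs.
\end{block}

\begin{lemma}\label{puncture}
\begin{itemize}
\item[a)] There is a nonempty system $A$ of arcs starting from $D$ such that $(F\cup D)_A$ is isotopic to a ribbon surface.
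\item[b)] If $G$ is ribbon, then the result of puncturing a given component of $G$ is isotopic to a ribbon surface, and its oriented isotopy class does not depend on the arc.
\end{itemize}
\end{lemma}

\begin{proof}
For b), recall that the exterior of a ribbon surface is built from its outer boundary with handles of index at least 2. So $\pi_1(S^3-\partial G)\to\pi_1(B^4-G)$ is onto. Hence the arc is homotopic, with its endpoints sliding, to a fixed short arc next to the boundary of the given component. In dimension 4, homotopic arcs are isotopic. Puncturing along the short arc only adds a saddle.

For a), make $|x|^2$ Morse on $D$. From each local maximum choose an arc to $S^3$ along which $|x|^2$ increases. By general position these arcs are disjoint from each other, from $F$ and from the rest of $D$. Pulling the maxima along them across $S^3$ removes the maxima, and it realizes the punctures. By b) we can add one more arc if necessary.
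\end{proof}

\begin{block}
\emph{Proof of Theorem \ref{reverse}.} Let $A$ be as in Lemma \ref{puncture}\,a). Let $A'$ be a small perturbation of $f^{-1}(A)$ disjoint from $A$, where $f$ is given by Lemma \ref{symmetry}. We define $G=F\cup Q$ to be any ribbon surface isotopic to $(F\cup D)_{A\cup A'}$, where $Q$ is the punctured disk.

The diffeomorphism $f$ takes $(F\cup D)_{A\cup A'}$ to $-(F\cup D)_{f(A')\cup f(A)}$. Since $f(A')$ is isotopic to $A$, each of these two surfaces is obtained, up to orientation, by making the same number of further punctures in the planar component of $(F\cup D)_A$. By Lemma \ref{puncture}\,b), some orientation preserving diffeomorphism $g$ of $B^4$ takes $G$ to $-G$.

We can assume that $g$ is isotopic to the identity. Indeed, by Cerf's theorem \cite{Ce} it is isotopic to a diffeomorphism $g'$ supported in the interior of $B^4$. After shrinking, $g'$ is supported in a ball disjoint from $G$, and we replace $g$ by $g\circ g'^{-1}$. So $G$ is isotopic to $-G$.

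Now let $u_\tau$ be any ambient isotopy with $u_1(G)=-G$, and suppose that $u_\tau(F)$ is a ribbon isotopy. Since $Q$ has at least three boundary components, $u_1$ preserves both $F$ and $Q$. Write $\partial Q=\partial D\cup U$, where $U$ is the split unlink created by the punctures. The knot $\partial D$ is the only component of $\partial Q$ which links $J_1$, so $u_1(\partial D)=-\partial D$. As $u_1$ also reverses $F$, the linking numbers \eqref{linking} show that it preserves each of $J_1$ and $J_2$.

Add an outer collar to $B^4$. Extend $u_\tau$, $F$ and $\partial D$ radially over it, and cap off $U$ there. This recovers the pair $(F,D)$, with $F$ ribbon and $u_\tau(F)$ still a ribbon isotopy. The disks $u_1(D)$ and $-D$ now differ only by the choice of the caps for $U$ in $M\times[0,1]$, where $M=S^3-(J\cup\partial D)$.

By \eqref{linking} the link $J\cup\partial D$ is not split, so $M$ is irreducible. Lemma \ref{caps} in the Appendix then shows that $u_1(D)$ is isotopic to $-D$ in the complement of $F$. This contradicts Theorem \ref{disk}\,b). \qed
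\end{block}

\begin{block}
\emph{Proof of Theorem \ref{main}.} Let $G$ and $g$ be as above, both radial near $S^3$. Choose a non-invertible oriented knot $Y\subset S^3-\partial G$ (cf.\ \cite{Tr}) with
$$\lk(Y,J_1)=1,\qquad \lk(Y,J_2)=0.$$
Let $V$ be a thin annulus in $S^3-\partial G$ with core $Y$, with its interior pushed slightly into $B^4$. Then
$$G_0=G\cup V\qquad\text{and}\qquad G_1=g(G_0)=G\cup g(V)$$
are isotopic orientable ribbon surfaces.

Suppose that a ribbon isotopy $u_\tau$ takes $G_0$ to $G_1$, regardless of orientations. All the components of $\partial G$ are unknots, so $u_1(V)=g(V)$ and $u_1(G)=G$. Consider $w=g^{-1}\circ u_1$. It preserves $V$, $F$ and $Q$.

Orient both components of $\partial V$ parallel to $Y$. Since $Y$ is not invertible, $w$ preserves these orientations. The linking numbers of $Y$ then show that $w$ preserves $J_1$ with its orientation. By \eqref{linking}, it also preserves $\partial D$ with its orientation. Therefore $w$ preserves the orientation of $G$, and $u_1(G)=-G$. This contradicts Theorem \ref{reverse}, so $G_0$ and $G_1$ are not ribbon isotopic.

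For the last statement, take a split union of $n$ ribbon surfaces isotopic to $G$, and $n$ non-invertible knots $Y_1,\dots,Y_n$ which are distinct as unoriented knots \cite{Tr}. Using $Y_i$, complete the $i$-th copy of $G$ in one of the two ways $G_0$, $G_1$. The $2^n$ resulting surfaces are all isotopic.

An isotopy between two of them must match their $i$-th parts, because these are recognized by the knot type of $Y_i$ and by linking numbers. If it is a ribbon isotopy, then so is its restriction to each part. By the argument above, the two surfaces have then been completed in the same way for every $i$. \qed
\end{block}

\section{Appendix: capping off an unlink}

Let $M$ be a 3-manifold, and let $\mathcal D$ be a system of disjoint disks in $M$ with boundary $U$. Pushing their interiors into $M\times[0,1]$, we get a system of disks bounded by $U\times\{0\}$, which we call the \emph{caps} determined by $\mathcal D$. The following fact is standard. We include the proof for completeness.

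\begin{lemma}\label{caps}
If $M$ is orientable and irreducible, then the caps depend only on $U$, up to isotopy relative to the boundary.
\end{lemma}

\begin{proof}
First let two systems differ in a single disk. Since the disks of a system are disjoint, the heights to which they are pushed can be chosen independently. Push the common disks to height $1/3$ and the remaining one to height $2/3$. Two disks with the same boundary in an irreducible 3-manifold are isotopic relative to the boundary. Performing this isotopy in $M\times\{2/3\}$ relates the two systems of caps.

Now let $\mathcal D$ and $\mathcal D'$ be arbitrary. They induce the same framing on $U$, so we can assume that their interiors meet transversely in circles. Take a circle which is innermost on $\mathcal D'$. Replace the subdisk it bounds in $\mathcal D$ by a parallel copy of the subdisk it bounds in $\mathcal D'$. This changes a single disk of $\mathcal D$ and reduces the number of circles. When no circles are left, we can replace the disks of $\mathcal D$ by those of $\mathcal D'$ one at a time.
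\end{proof}

\end{document}
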